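\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\step}[2]{\par\medskip\noindent\underline{\textit{Step #1:}} \textit{#2.}\ }
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sm}{\setminus}
\newcommand{\mres}{\mathbin{\llcorner}}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\bd}{bd}
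\DeclareMathOperator{\id}{id}

\title[Real and integral fillings of cycles with doubling support]{Real and integral fillings of cycles with doubling support in Banach and metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Metric currents; Plateau's problem; Filling volume; Doubling spaces; Lifting of cycles.}
\subjclass[2020]{49Q15, 53C23, 28A75}

\begin{document}

\begin{abstract}
Let $T$ be an integral cycle with compact doubling support in a complete quasiconvex metric space with coning inequalities. We prove that the least mass of an integral current bounded by $T$ is at most a constant times the least mass of a normal current bounded by $T$. In Banach spaces and $\mathrm{CAT}(0)$ spaces, of finite or infinite dimension, the constant depends only on the dimension of $T$ and on the doubling constant of its support. In particular, Gromov's filling volume of a closed oriented manifold of nonnegative Ricci curvature changes by at most a dimensional factor when integer coefficients are replaced by real ones.
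\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The oriented Plateau problem can be posed with integer or with real multiplicities. The first version is the geometric one, since its competitors are generalised surfaces. The second is a convex problem, whose value can be estimated from below by differential forms. The two values need not agree. A boundary traversed twice may be spanned by less than twice the area needed to span it once, and half of such a surface is then a real filling which is cheaper than every integral one. This paper studies how large the discrepancy can be, and which data control it.

\smallskip
\textbf{Earlier work and aim of the paper.} The phenomenon was discovered by L.~C.~Young~\cite{LCY} for curves in $\R^4$, and further examples were given by Morgan~\cite{Mor} and White~\cite{Whi}. Federer~\cite{Fed} showed that the real filling volume of a Euclidean cycle $T$ is the limit of the integral filling volume of $nT$ divided by $n$. White asked whether the ratio of the two filling volumes is bounded \cite[Problem 1.13]{Bro}. R.~Young~\cite{You} compared the integral filling volumes of $T$ and $nT$ in $\R^N$ for each fixed $n$. Recently Gennaioli, Marinucci, Rindler and Turnbull~\cite{GMRT} answered White's question affirmatively.

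Both proofs take place on the cubical grid of $\R^N$, and their constants depend on $N$. They leave open whether there is a comparison which does not involve the dimension of the ambient space. This matters as soon as one turns to the currents of Ambrosio and Kirchheim~\cite{AK}, whose natural ambient spaces are often infinite-dimensional. The basic example is Gromov's filling volume of a Riemannian manifold $M$, which is computed in $\ell^\infty(M)$ and can be defined with various coefficients \cite{Gro,Bru}. Our aim is to prove a comparison in which the only dimension restriction is placed on the boundary.

\smallskip
\textbf{Setting of the problem.} Let $X$ be a complete metric space and let $k\geq2$. We write $\N_k(X)$ and $\I_k(X)$ for the normal and the integral $k$-currents in $X$, and $\M$ for the mass. For a cycle $T\in\I_{k-1}(X)$ we set
\begin{align*}
\Fill^{\Z}_X(T)&:=\inf\{\M(S)\colon S\in\I_k(X),\ \partial S=T\}\,,\\
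\Fill^{\R}_X(T)&:=\inf\{\M(R)\colon R\in\N_k(X),\ \partial R=T\}\,.
\end{align*}
The space $X$ is \emph{quasiconvex} with constant $c_X$ if any two points $x,x'$ are joined by a curve of length at most $c_X\,d(x,x')$. It has \emph{coning inequalities up to dimension $k-1$} with constant $c_X$ if
\[
\Fill^{\Z}_X(T)\leq c_X\diam(\spt T)\,\M(T)
\]
for all cycles $T\in\I_m(X)$ with bounded support and all $1\leq m\leq k-1$. Banach spaces and complete $\mathrm{CAT}(0)$ spaces have both properties, with $c_X$ depending only on $k$ \cite{Wen05}. Finally, a metric space is \emph{$\lambda$-doubling} if each of its balls can be covered by $\lambda$ balls of half the radius.

\smallskip
\textbf{Main result.} We prove the following.

\begin{theorem}\label{thm:main}
Let $k\geq2$, and let $X$ be a complete metric space which is quasiconvex and has coning inequalities up to dimension $k-1$, with constant $c_X$. Let $T\in\I_{k-1}(X)$ be a cycle whose support is compact and $\lambda$-doubling. Then
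\[
\Fill^{\R}_X(T)\leq\Fill^{\Z}_X(T)\leq C\,\Fill^{\R}_X(T)\,,
\]
where $C$ depends only on $k$, $\lambda$ and $c_X$.
\end{theorem}

Neither $X$ nor the supports of the real fillings are assumed to be locally compact or finite-dimensional in any sense. We record two consequences.

\begin{corollary}\label{cor:banach}
There is a constant $C=C(k,\lambda)$ such that, for every Banach space or complete $\mathrm{CAT}(0)$ space $X$ and every cycle $T\in\I_{k-1}(X)$ with compact $\lambda$-doubling support,
\[
n\,\Fill^{\Z}_X(T)\leq C\,\Fill^{\Z}_X(nT)\quad\text{for all integers }n\geq1\,.
\]
\end{corollary}

For a closed, connected, oriented Riemannian manifold $M$, let $\mathrm{FillVol}(M;\Z)$ and $\mathrm{FillVol}(M;\R)$ denote the two filling volumes of its fundamental cycle under the Kuratowski embedding $M\subset\ell^\infty(M)$.

\begin{corollary}\label{cor:gromov}
If $\dim M=m$ and $\mathrm{Ric}_M\geq-\kappa\,(\diam M)^{-2}$ for some $\kappa\geq0$, then
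\[
\mathrm{FillVol}(M;\Z)\leq C(m,\kappa)\,\mathrm{FillVol}(M;\R)\,.
\]
\end{corollary}

No lower bound on the volume or the injectivity radius is required.

\smallskip
\textbf{Outline of the proof and sources of the ideas.} We replace $X$ by a finite simplicial complex $Y$, built from nets of $\spt T$ at all dyadic scales. This is a hyperbolic filling in the sense of~\cite{BP}. An arbitrary real filling of $T$ can be transferred to $Y$ by iterated slicing. The idea of moving fillings to such a complex of Whitney type and back again is taken from Basso, Wenger and Young~\cite{BWY}, who use it for integral currents. As in~\cite{GMRT}, the problem then reduces to lifting a cycle with coefficients in $\R/\Z$ to a real cycle of comparable mass. The lifting statement in $Y$ is Theorem~\ref{thm:lift}.

Its proof follows the two-stage plan of~\cite{You}: first split the cycle into regular pieces, and then cut each piece along stopping-time regions. The tools used there for both stages, quasiminimal sets and Euclidean uniform rectifiability, are not available in $Y$. We work instead with a single chain $H$, a cone over the cycle passing through all scales, which is obtained from random partitions of the kind introduced in~\cite{CKR}. Where the coefficients of $H$ are small, the lifting is immediate. Near each remaining simplex we find a definite portion of the cycle on which a $k$-tuple of distance functions is bi-Lipschitz down to a stopping scale (Proposition~\ref{prop:piece}). This is modelled on the big-piece theorems of David~\cite{Dav} and Jones~\cite{Jon}, and relies on a discrete form of Jerrard's observation that slices have bounded variation (see \cite[Section 7]{AK}). Over such a portion the lifting problem has codimension one, and it is solved by the averaging argument of D\'avila and Ignat~\cite{DI}.

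We close with some remarks on the scope of the result. The proof does not use the theorems of~\cite{You,GMRT}, and for $X=\R^N$ it recovers their filling inequalities. Conversely, if $X$ is a Banach space and $\spt T$ admits a bi-Lipschitz embedding into $\R^N$, then Lipschitz extension~\cite{JLS} and~\cite{GMRT} give a comparison with a constant depending on $N$ and on the distortion. This does not yield Theorem~\ref{thm:main}, because even doubling surfaces may fail to embed into any $\R^N$ \cite{Laa}. Some assumption on $X$ is necessary, as a noncontractible loop in the projective plane shows. We prove nothing about boundaries whose support is not doubling, and we do not optimise the dependence of $C$ on $\lambda$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Set up for the discrete problem}\label{sec:discrete}

Here we define the complex $Y$ and the cone over a cycle, and prove their basic properties.

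\subsection{Notation}
The integer $k\geq2$ is fixed. The letters $C$ and $c$ denote positive constants which may vary from line to line and which, until Section~\ref{sec:final}, depend only on $k$ and $\lambda$. Any further dependence is indicated in brackets. Balls are closed, and $\R^k$ carries the maximum norm. For $\theta\in\R/\Z$ we let $|\theta|\leq\frac12$ be the distance from $\theta$ to $0$. Simplicial chains are oriented, and a symbol $[v_0,\dots,v_m]$ with a repeated vertex is zero. We write $v*[v_0,\dots,v_m]:=[v,v_0,\dots,v_m]$.

\subsection{The multiscale complex}
Let $Z$ be a nonempty compact $\lambda$-doubling metric space and let $\delta>0$. Fix $J\geq1$ with $2^J\delta>\diam Z$. For $0\leq j\leq J$ let $Z_j\subset Z$ be a maximal set of points at mutual distance at least $2^j\delta$. Every point of $Z$ is at distance less than $2^j\delta$ from $Z_j$, and $Z_J$ is a single point.

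A \emph{vertex} of \emph{level} $j$ is a pair $v=(x,j)$ with $x\in Z_j$. We put
\[
x_v:=x\,,\qquad \ell_v:=2^j\delta\,,\qquad B_v:=\{z\in Z\colon d(z,x_v)\leq8\ell_v\}\,.
\]
We order the finite set $V$ of all vertices so that the level is nondecreasing, and we orient simplices by this order. Let $\Delta$ be the complex of all nonempty subsets of $V$. Let $Y\subset\Delta$ consist of those $\sigma$ whose levels differ by at most one and for which $\bigcap_{v\in\sigma}B_v\neq\emptyset$.

For $\sigma\in Y$ we fix a point $x_\sigma$ in this intersection and set $\ell_\sigma:=\max_{v\in\sigma}\ell_v$. Thus $d(x_\sigma,x_v)\leq8\ell_\sigma$ for $v\in\sigma$, and
\begin{equation}\label{eq:adjacent}
\ell_\sigma\leq2\ell_{\sigma'}\quad\text{and}\quad d(x_\sigma,x_{\sigma'})\leq16\,\ell_{\sigma'}\qquad\text{if $\sigma,\sigma'\in Y$ share a vertex.}
\end{equation}
By the doubling property, for all $z\in Z$ and $\ell,t>0$,
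\begin{equation}\label{eq:count}
\#\{\sigma\in Y\colon \ell_\sigma=\ell,\ d(x_\sigma,z)\leq t\ell\}\leq C(t)\,.
\end{equation}
Unless stated otherwise, $\sigma$ now denotes a $k$-simplex and $\tau$ a $(k+1)$-simplex of $Y$. We call $\tau$ a \emph{coface} of $\sigma$ if $\sigma\subset\tau$. By \eqref{eq:adjacent} and \eqref{eq:count}, each $\sigma$ has at most $n_0$ cofaces, where $n_0=n_0(k,\lambda)\geq1$.

For $x\in Z$ and $t>0$ we define the \emph{boxes}
\[
Q(x,t):=\{\sigma\colon d(x,x_\sigma)+\ell_\sigma\leq t\}\,,\qquad Q_\tau:=Q(x_\tau,17\ell_\tau)\,.
\]
Note that $Q(x,t)\subset Q(x',t+d(x,x'))$. Hence Vitali's argument applies: every finite family of boxes has a disjoint subfamily $Q(x_i,t_i)$ such that the boxes $Q(x_i,3t_i)$ cover the union of the family.

\subsection{Discrete cycles and their liftings}
For a $k$-chain $A$ of $Y$ with coefficients in $\R$ or $\R/\Z$, and a set $F$ of $k$-simplices, we put
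\[
\mu_A(F):=\sum_{\sigma\in F}|A(\sigma)|\,\ell_\sigma^k\,,
\]
and we let $\M(A)$ be the total mass of $\mu_A$. For a simplex $\xi$ of $\Delta$ and a real $k$-chain $a$ of $\Delta$ we put
\[
|\xi|:=\diam\{x_v\colon v\in\xi\}\,,\qquad \|a\|:=\sum_\xi|a(\xi)|\,|\xi|^k\,.
\]
If $a$ is a chain of $Y$, then $\|a\|\leq16^k\M(a)$.

\begin{definition}
A \emph{discrete cycle} is a $k$-cycle $A$ of $Y$ with coefficients in $\R/\Z$. A \emph{lifting} of $A$ is a real $k$-cycle of $\Delta$ whose reduction modulo $\Z$ equals $A$.
\end{definition}

\subsection{The cone over a discrete cycle}\label{subsec:cone}
Let $A$ be a discrete cycle. Let $y=(y_w)_{w\in V}$ be independent random radii, with $y_w$ uniformly distributed in $[\ell_w,2\ell_w]$. We say that $w$ \emph{cuts} a set of vertices if some, but not all, of the corresponding points $x_v$ lie in $B(x_w,y_w)$.

For $z\in Z$ let $q_j(z)$ be the first vertex $w$ of level $j$ with $d(z,x_w)\leq y_w$. Define $\pi_j\colon V\to V$ by $\pi_j(v):=q_j(x_v)$ if $v$ has level less than $j$, and $\pi_j(v):=v$ otherwise. Then $\pi_0=\id$, the map $\pi_J$ is constant, and $B_v\subset B_{\pi_j(v)}$. For a simplex of $Y$ with vertices $v_0<\dots<v_m$ put
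\begin{equation}\label{eq:prism}
h_j[v_0,\dots,v_m]:=\sum_{p=0}^m(-1)^p[\pi_jv_0,\dots,\pi_jv_p,\pi_{j+1}v_p,\dots,\pi_{j+1}v_m]\,.
\end{equation}
If all the $v_i$ have level at least $j+1$, then every term vanishes. Otherwise they all have level at most $j+1$, so each $\pi_jv_i$ has level $j$ or $j+1$, and each $\pi_{j+1}v_i$ has level $j+1$. Thus \eqref{eq:prism} is a chain of $Y$. The prism identity $\partial h_j+h_j\partial=\pi_{j+1}-\pi_j$ shows that
\[
H^y:=-\sum_{j=0}^{J-1}h_jA\qquad\text{satisfies}\qquad\partial H^y=A\,.
\]
Let $\kappa^y_\tau(\sigma)\in\Z$ be the coefficient of $\tau$ in $-\sum_jh_j\sigma$, so that $H^y(\tau)=\sum_\sigma\kappa^y_\tau(\sigma)A(\sigma)$.

In the next lemma, a function $\omega$ of $k+1$ variables is called a \emph{cocycle} if
\[
\sum_{i=0}^{k+1}(-1)^i\omega(\chi_0,\dots,\widehat{\chi_i},\dots,\chi_{k+1})=0\quad\text{for all }\chi_0,\dots,\chi_{k+1}\,.
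\]

\begin{lemma}\label{lem:coeff}
For each $\tau$ there are a set $I_\tau$ of $k$ vertices of $\tau$ and a cocycle $\omega\colon(\{0,1\}^{I_\tau})^{k+1}\to\{0,\pm1\}$ with the following properties. For $z\in Z$, $u\in\R^{I_\tau}\cong\R^k$, $v\in V$ and $\sigma=[v_0,\dots,v_k]$ with $v_0<\dots<v_k$, put
\begin{gather*}
f_\tau(z):=\big(d(z,x_w)\big)_{w\in I_\tau}\,,\qquad y_\tau:=(y_w)_{w\in I_\tau}\,,\\
\chi^u(v):=\big(\one_{\{d(x_v,x_w)\leq u_w\}}\big)_{w\in I_\tau}\,,\qquad
\omega^u(\sigma):=\omega\big(\chi^u(v_0),\dots,\chi^u(v_k)\big)\,.
\end{gather*}
\begin{enumerate}[label=(\roman*)]
\item If $\kappa^y_\tau(\sigma)\neq0$, then $|\kappa^y_\tau(\sigma)|\leq k+1$, $\sigma\in Q_\tau$, and $|f_\tau(x_\sigma)-y_\tau|\leq50\ell_\sigma$.
\item The cocycle $\omega$ vanishes if two consecutive arguments coincide, and also if some coordinate has the same value in all the arguments. In particular, $\omega^u(\sigma)\neq0$ implies $|f_\tau(x_\sigma)-u|\leq8\ell_\sigma$.
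\item Let $F$ be a set of simplices $\sigma$ with $\ell_\sigma\leq\ell_\tau/4$. Suppose that the set of all their vertices is cut by no $w\notin I_\tau$ with $\ell_w\in\{\ell_\tau/2,\ell_\tau\}$. Then either $\kappa^y_\tau=0$ on $F$, or $\kappa^y_\tau=\omega^{y_\tau}$ on $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the discussion after \eqref{eq:prism}, $\tau$ can occur in $h_j\sigma$ only if its highest level is $j+1$ and $\ell_\sigma\leq\ell_\tau$. In that case $x_\sigma\in B_w$ for all $w\in\tau$, so $d(x_\sigma,x_\tau)\leq16\ell_\tau$. This proves the first two assertions in (i). If $\ell_\sigma\geq\ell_\tau/2$, the third holds for any choice of $I_\tau$, since all coordinates of $f_\tau(x_\sigma)$ and $y_\tau$ lie in $[0,8\ell_\tau]$.

If $\ell_\sigma\leq\ell_\tau/4$, then all vertices of $\sigma$ have level less than $j$, and every term of $h_j\sigma$ has vertices of both levels $j$ and $j+1$. Hence, if $\tau$ has only one level, we can take $\omega=0$ and any $I_\tau$.

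Otherwise write $\tau=[a_0,\dots,a_p,b_0,\dots,b_{k-p}]$ in increasing order, with the $a_i$ of level $j$ and the $b_i$ of level $j+1$. Let $I_\tau:=\tau\sm\{a_p,b_{k-p}\}$. Let $\omega_a$ assign to a rearrangement of $(a_0,\dots,a_p)$ its sign, and to any other $(p+1)$-tuple of vertices the value $0$. Define $\omega_b$ in the same way. For $\ell_\sigma\leq\ell_\tau/4$ we have
\begin{equation}\label{eq:cup}
\begin{split}
\kappa^y_\tau(\sigma)=(-1)^{p+1}\,&\omega_a\big(q_j(x_{v_0}),\dots,q_j(x_{v_p})\big)\\
&\cdot\omega_b\big(q_{j+1}(x_{v_p}),\dots,q_{j+1}(x_{v_k})\big)\,.
\end{split}
\end{equation}
Suppose this is not zero and let $i<p$. One vertex of $\sigma$ is sent to $a_i$ and another to $a_p$, so $a_i$ cuts $\sigma$. The same holds for $b_i$ with $i<k-p$. Therefore $|f_\tau(x_\sigma)-y_\tau|\leq8\ell_\sigma$, which completes (i).

For $\chi\in\{0,1\}^{I_\tau}$ let $\bar a(\chi)$ be the first $a_i$ with $i<p$ and $\chi_{a_i}=1$, or $a_p$ if there is none. Define $\bar b(\chi)$ likewise, and set
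\[
\omega(\chi_0,\dots,\chi_k):=(-1)^{p+1}\,\omega_a\big(\bar a(\chi_0),\dots,\bar a(\chi_p)\big)\,\omega_b\big(\bar b(\chi_p),\dots,\bar b(\chi_k)\big)\,.
\]
On the set $\{a_0,\dots,a_p\}$ the coboundary of $\omega_a$ is an alternating function of $p+2$ variables, hence zero, and similarly for $\omega_b$. So $\omega$ is a cup product of cocycles, and thus a cocycle. Two consecutive arguments of $\omega$ always enter a common factor. Together with the argument just given for \eqref{eq:cup}, this proves (ii).

In the situation of (iii), let $P$ be the set of points $x_v$ with $v$ a vertex of a simplex in $F$. For each $w\notin I_\tau$ of level $j$, the ball $B(x_w,y_w)$ either contains or misses $P$. If it contains $P$ for some such $w<a_p$, or if it misses $P$ for $w=a_p$, then $q_j$ omits the value $a_p$ on $P$, and $\kappa^y_\tau=0$ on $F$. Otherwise $q_j(x_v)=\bar a(\chi^{y_\tau}(v))$ for all $x_v\in P$. The same alternative holds at level $j+1$, and (iii) follows from \eqref{eq:cup}.
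\end{proof}

We define $e(\tau):=\EE\,|H^y(\tau)|$. The density of $y_\tau$ is at most $(2/\ell_\tau)^k$, so Lemma~\ref{lem:coeff}(i) gives
\begin{equation}\label{eq:e}
e(\tau)\,\ell_\tau^k\leq C\mu_A(Q_\tau)\,.
\end{equation}

\begin{lemma}\label{lem:choice}
There are $C_1=C_1(k,\lambda)$ and a choice of the radii such that $|H^y(\tau)|\leq C_1e(\tau)$ for all $\tau$.
\end{lemma}

\begin{proof}
The coefficient $H^y(\tau)$ depends only on the radii $y_w$ with $\ell_w\in\{\ell_\tau/2,\ell_\tau\}$ and $d(x_w,x_\tau)\leq30\ell_\tau$. By \eqref{eq:count} there is $m=m(k,\lambda)$ such that each coefficient depends on at most $m$ radii and each radius affects at most $m$ coefficients. Fix the radii one at a time. By Markov's inequality, each can be chosen so that none of the affected conditional expectations of $|H^y(\tau)|$ grows by a factor larger than $2m$. The claim follows with $C_1=(2m)^m$.
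\end{proof}

We fix such a choice, denote the resulting chain by $H$, and call it the \emph{cone} over $A$. The symbol $H^y$ still denotes the random chain.

\subsection{Cutting the cone}
For a set $U$ of $(k+1)$-simplices let $H_U$ be the restriction of $H$ to $U$. We call $\sigma$ \emph{mixed} for $U$ if it has cofaces both in $U$ and outside $U$, and we let $\bd U$ be the set of all cofaces of mixed simplices. Since $\partial H=A$, the discrete cycle $\partial H_U$ satisfies
\begin{equation}\label{eq:cut}
\begin{aligned}
\partial H_U(\sigma)&=A(\sigma)&&\text{if all cofaces of $\sigma$ are in $U$,}\\
\partial H_U(\sigma)&=0&&\text{if no coface of $\sigma$ is in $U$,}\\
|\partial H_U(\sigma)|&\leq\textstyle\sum_{\tau\supset\sigma}|H(\tau)|&&\text{if $\sigma$ is mixed.}
\end{aligned}
\end{equation}
Given a $1$-Lipschitz function $\rho\colon Z\to[0,\infty)$ and $s>0$, we consider the regions
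\begin{align*}
U^{\rm below}(\rho,s)&:=\{\tau\colon\ell_\tau\leq s,\ 200\ell_\tau<\rho(x_\tau)\}\,,\\
U^{\rm above}(\rho,s)&:=\{\tau\colon\ell_\tau\leq s,\ 200\ell_\tau\geq\rho(x_\tau)\}\,.
\end{align*}

\begin{lemma}\label{lem:layer}
Let $U$ be one of these two regions. Every $\tau\in\bd U$ has $\ell_\tau\leq2s$. If $\tau\in\bd U$ and $\ell_\tau\leq s/2$, then
\begin{equation}\label{eq:layer}
50\ell_\tau\leq\rho(x_\sigma)\leq500\ell_\tau\quad\text{for all }\sigma\in Q_\tau\,.
\end{equation}
Moreover, for every $W\subset\bd U$,
\begin{equation}\label{eq:layer-sum}
\sum_{\tau\in W}|H(\tau)|\,\ell_\tau^k\leq C\mu_A\Big(\bigcup_{\tau\in W}Q_\tau\Big)\,.
\end{equation}
\end{lemma}

\begin{proof}
A simplex $\tau\in\bd U$ shares a face with some $\tau'\in U$ and some $\tau''\notin U$. By \eqref{eq:adjacent}, $\ell_\tau\leq2s$. If $\ell_\tau\leq s/2$, then $\ell_{\tau''}\leq s$, so one of $\tau',\tau''$ lies in $U^{\rm below}(\rho,s)$ and the other in $U^{\rm above}(\rho,s)$. Then \eqref{eq:adjacent} gives $84\ell_\tau\leq\rho(x_\tau)\leq416\ell_\tau$, whence \eqref{eq:layer}.

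It follows that, for a given $\sigma$, the simplices $\tau\in\bd U$ with $\sigma\in Q_\tau$ have a bounded number of possible sizes $\ell_\tau$. By \eqref{eq:count} there are at most $C$ of them. Now \eqref{eq:layer-sum} follows from Lemma~\ref{lem:choice} and \eqref{eq:e}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Set up for the continuum problem}

We state the facts about metric currents that we need, and then transfer a real filling to $Y$.

\subsection{Slices and cones}
We follow the conventions of~\cite{AK}. In particular, mass measures are concentrated on $\sigma$-compact sets.

Let $U$ be a normal current of positive dimension and let $\rho$ be a $1$-Lipschitz function. By \cite[Theorems 5.6 and 5.7]{AK}, for almost every $t$ the slice
\[
\langle U,\rho,t\rangle:=\partial(U\mres\{\rho\leq t\})-(\partial U)\mres\{\rho\leq t\}
\]
is a normal current supported in $\spt U\cap\{\rho=t\}$, and it is integral if $U$ is. Furthermore,
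\begin{equation}\label{eq:slice}
\int_{-\infty}^b\M(\langle U,\rho,t\rangle)\,dt\leq\|U\|(\{\rho\leq b\})\quad\text{for all }b\in\R\,.
\end{equation}
We regard real numbers as chains and currents of dimension $-1$, and put $\partial U:=U(1)$ for a $0$-current $U$. Simplicial chains are augmented in the same way, with $v*1:=[v]$.

Let $E$ be a Banach space and let $x\in E$. The cone $K_x$ with vertex $x$ is an additive operator on integral currents with bounded support, with $K_x1$ the unit mass at $x$. It satisfies $\partial K_x+K_x\partial=\id$. If $U$ has dimension between $0$ and $k$ and is supported in $B(x,r)$, then $K_xU$ is supported in the same ball and $\M(K_xU)\leq Cr\M(U)$; see \cite[Section 2]{Wen05}. The cone over an affine simplex is the affine simplex with the additional first vertex $x$.

\subsection{Isoperimetric inequalities and weak convergence}
We use two theorems of Wenger, \cite[Theorem 1.2]{Wen05} and \cite[Theorem 1.4]{Wen07}.

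\begin{theorem}\label{thm:wenger}
Let $X$ be as in Theorem~\ref{thm:main} and let $1\leq m\leq k-1$.
\begin{enumerate}[label=(\roman*)]
\item Every cycle $T\in\I_m(X)$ bounds some $S\in\I_{m+1}(X)$ with
\[
\M(S)\leq C(k,c_X)\,\M(T)^{(m+1)/m}\,.
\]
\item If cycles $T_n\in\I_m(X)$ of uniformly bounded mass converge weakly to $T\in\I_m(X)$, then $\Fill^{\Z}_X(T-T_n)\to0$.
\end{enumerate}
\end{theorem}

\subsection{Discretisation of a real filling}
If $Z$ lies in a Banach space $E$, we let $\psi$ be the chain map which sends a simplex $[v_0,\dots,v_m]$ of $\Delta$ to the current of the affine simplex with vertices $x_{v_0},\dots,x_{v_m}$.

\begin{proposition}\label{prop:discretise}
Let $E$ be a Banach space and let $R\in\N_k(E)$. Suppose that $T:=\partial R$ is integral and that $Z:=\spt T$ is nonempty, compact and $\lambda$-doubling. For every $\delta>0$ there is a real $k$-chain $a$ of $Y$ such that $\partial a$ has integer coefficients, $\partial a$ involves only vertices of level $0$, and
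\[
\M(a)\leq C\M(R)\,,\qquad\delta^{k-1}\sum_\xi|\partial a(\xi)|\leq C\M(T)\,,\qquad\Fill^{\Z}_E(T-\psi\partial a)\leq C\delta\,\M(T)\,.
\]
\end{proposition}

\begin{proof}
List the vertices as $v_1<\dots<v_N$, and write $\ell_i:=\ell_{v_i}$ and $\rho_i:=d(\cdot,x_{v_i})$. In Step~3 we choose radii $t_i\in[3\ell_i,4\ell_i]$ for $i<N$. We put $t_N:=+\infty$.

\step{1}{A chain map}
Define
\[
L_iU:=U\mres\{\rho_i\leq t_i\}\,,\qquad O_i:=\id-L_i\,,\qquad S_i:=\partial L_i-L_i\partial\,,
\]
with $L_i:=0$ in dimension $-1$. Thus $S_iU$ is a slice if $\dim U\geq1$, and $S_iU=(L_iU)(1)$ if $\dim U=0$. We have
\begin{equation}\label{eq:commute}
\partial O_i=O_i\partial-S_i\,,\qquad\partial S_i=-S_i\partial\,.
\end{equation}
Let $\mathcal D_1$ be the graded group generated by $R$, $T$ and the real numbers, and let $\mathcal D_{i+1}:=O_i\mathcal D_i+S_i\mathcal D_i$. By \eqref{eq:commute} these groups are closed under $\partial$. They are finitely generated in nonnegative dimensions. So, if each $t_i$ avoids a null set determined by the previous radii, then they consist of normal currents, and all currents derived from $T$ are integral. Since $t_N=+\infty$, the group $\mathcal D_{N+1}$ contains only real numbers.

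Define maps $P_i$ from $\mathcal D_i$ to the real chains of $\Delta$ by
\[
P_{N+1}:=\id\,,\qquad P_i:=P_{i+1}O_i+v_i*P_{i+1}S_i\,.
\]
If $P_{i+1}$ commutes with $\partial$, then by \eqref{eq:commute}
\[
\partial P_i=P_{i+1}(O_i\partial-S_i)+P_{i+1}S_i+v_i*P_{i+1}S_i\partial=P_i\partial\,.
\]
Hence $P_1$ is a chain map. We set $a:=P_1R$. Then $\partial a=P_1T$ has integer coefficients.

\step{2}{Supports}
Let $U\in\{R,T\}$ have dimension $m$. For $i_1<\dots<i_p$ let $U_{i_1\dots i_p}$ be obtained from $U$ by applying, for $i=1,\dots,i_p$ in turn, the operator $S_i$ if $i\in\{i_1,\dots,i_p\}$ and $O_i$ otherwise. For $p=0$ this is $U$ itself, and for $p=m+1$ it is a number. Unwinding the recursion gives
\begin{equation}\label{eq:P}
P_1U=\sum_{i_1<\dots<i_{m+1}}U_{i_1\dots i_{m+1}}\,[v_{i_1},\dots,v_{i_{m+1}}]\,.
\end{equation}
If $p\geq1$ and $U_{i_1\dots i_p}\neq0$, there is a point $x\in\spt U$ with $\rho_i(x)\leq t_i$ for $i\in\{i_1,\dots,i_p\}$ and $\rho_i(x)\geq t_i$ for all $i<i_p$.

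We use the following observation. If $v_i$ has level $j<J$ and $\rho_i(x)\leq4\ell_i$, then some $v_h$ of level $j+1$ satisfies
\begin{equation}\label{eq:absorb}
\rho_h(x)<4\ell_i+\ell_h=3\ell_h\leq t_h\,.
\end{equation}
Consequently the levels of $v_{i_1},\dots,v_{i_p}$ differ by at most one. Moreover, $x_{v_{i_1}}$ lies in $B_v$ for each of these vertices $v$, by the triangle inequality through $x$ and because $B_{v_N}=Z$. So they span a simplex of $Y$. If $U=T$, then $x\in Z$ is at distance less than $\delta$ from $Z_0$, and all these vertices have level $0$.

\step{3}{Choice of the radii and mass bounds}
For $i<N$ let
\[
E_i:=\{\rho_i\leq4\ell_i\}\cap\bigcap_{h<i}\{\rho_h\geq t_h\}\,.
\]
By \eqref{eq:absorb} and the doubling property, no point lies in more than $C$ of these sets. Using \eqref{eq:slice} and Markov's inequality, we choose $t_1,t_2,\dots$ successively so that for both currents $U$ and all $0\leq p<m$,
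\[
\sum_{i_1<\dots<i_p<i}\ell_{i_1}\cdots\ell_{i_p}\ell_i\,\M(U_{i_1\dots i_pi})\leq4k\sum_{i_1<\dots<i_p<i}\ell_{i_1}\cdots\ell_{i_p}\,\|U_{i_1\dots i_p}\|(E_i)\,.
\]
This is possible because there are fewer than $2k$ conditions on $t_i$. Since $S_N$ vanishes in positive dimensions, summing over $i$ and arguing by induction on $p$ gives
\begin{equation}\label{eq:bp}
\sum_{i_1<\dots<i_p}\ell_{i_1}\cdots\ell_{i_p}\,\M(U_{i_1\dots i_p})\leq C\M(U)\quad\text{for }0\leq p\leq m\,.
\end{equation}
For fixed $i_1<\dots<i_p$ with $p\leq m$, the currents
\[
U^i_{i_1\dots i_p}:=L_iO_{i-1}\cdots O_{i_p+1}U_{i_1\dots i_p}\qquad(i>i_p,\ \text{with }i_0:=0)
\]
are restrictions of $U_{i_1\dots i_p}$ to disjoint sets. So their masses add up to at most $\M(U_{i_1\dots i_p})$. The coefficients in \eqref{eq:P} are the numbers $U^i_{i_1\dots i_m}(1)$. Hence \eqref{eq:bp} and Step~2 give the first two estimates.

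\step{4}{The homotopy}
Write $K_i:=K_{x_{v_i}}$. On the subgroups of $\mathcal D_i$ derived from $T$ define
\[
\Gamma_{N+1}:=0\,,\qquad\Gamma_i:=K_iL_i+\Gamma_{i+1}O_i-K_i\Gamma_{i+1}S_i\,.
\]
We claim that $\partial\Gamma_i+\Gamma_i\partial=\id-\psi P_i$. If this holds for $i+1$, then \eqref{eq:commute} yields
\begin{align*}
\partial\Gamma_i+\Gamma_i\partial&=L_i-K_iS_i+(\partial\Gamma_{i+1}+\Gamma_{i+1}\partial)O_i+K_i(\partial\Gamma_{i+1}+\Gamma_{i+1}\partial)S_i\\
&=\id-\psi P_{i+1}O_i-K_i\psi P_{i+1}S_i=\id-\psi P_i\,.
\end{align*}
In particular, $T-\psi\partial a=\partial\Gamma_1T$. The integral current $\Gamma_1T$ is the sum of the terms $(-1)^pK_{i_1}\cdots K_{i_p}K_iT^i_{i_1\dots i_p}$ with $0\leq p\leq k-1$. As in Step~2, the support of $T^i_{i_1\dots i_p}$ lies within distance $4\delta$ of all the cone points involved. Such a term therefore has mass at most $C\delta^{p+1}\M(T^i_{i_1\dots i_p})$, and \eqref{eq:bp} gives $\M(\Gamma_1T)\leq C\delta\M(T)$.
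\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Lifting in two special cases: small coefficients and codimension one}

We first treat the two classes of discrete cycles into which a general one will be decomposed.

\begin{lemma}\label{lem:small}
Let $B$ be a $(k+1)$-chain of $Y$ with coefficients in $\R/\Z$ such that $|B(\tau)|<1/(2n_0)$ for all $\tau$. Then $\partial B$ has a lifting $a$ with $\|a\|\leq C\M(\partial B)$.
\end{lemma}

\begin{proof}
Let $b$ be the real chain which reduces to $B$ and has $|b(\tau)|=|B(\tau)|$ for all $\tau$. The coefficients of $a:=\partial b$ lie in $(-\frac12,\frac12)$, so $\M(a)=\M(\partial B)$.
\end{proof}

\begin{proposition}\label{prop:codim}
Let $W\subset V$, let $L\geq1$, and let $f\colon Z\to\R^k$ be a $1$-Lipschitz map such that
\begin{equation}\label{eq:bilip}
d(x_v,x_w)\leq L\big(|f(x_v)-f(x_w)|+\ell_v+\ell_w\big)\quad\text{for all }v,w\in W\,.
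\end{equation}
Then every discrete cycle $A$ involving only vertices of $W$ has a lifting $a$ with $\|a\|\leq CL^k\M(A)$.
\end{proposition}

\begin{proof}
Let $Y_W$ be the complex of simplices of $Y$ of dimension at most $k$ with vertices in $W$. In this proof $\sigma$ may be any simplex of $Y_W$.

\step{1}{Transfer to a half-space}
Tile $\R^k\times(0,\infty)$ by the cubes $2^j(z+[0,1]^k)\times[2^j,2^{j+1}]$, where $j\in\Z$ and $z\in\Z^k$. Subdivide the bottom face of each cube by the top faces of the cubes beneath it, and let $\mathcal T$ be the barycentric subdivision of the resulting cell complex. A simplex of $\mathcal T$ containing a point of height $t$ has diameter at most $Ct$, and its heights lie in $[t/2,2t]$. By periodicity and scaling, the ball of radius $ct$ around a point of height $t$ lies in the open star of some vertex of $\mathcal T$.

Let $\Phi\colon Y_W\to\R^k\times(0,\infty)$ be affine on simplices, with $\Phi(v):=(f(x_v),\ell_v)$. The set $\Phi(\sigma)$ has diameter at most $C\ell_\sigma$, and its heights lie in $[\ell_\sigma/2,\ell_\sigma]$. Hence, after a number of barycentric subdivisions of $Y_W$ depending only on $k$, the map $\Phi$ has a simplicial approximation $\varphi$ with values in $\mathcal T$. Let $\alpha$ be the chain map given by subdivision followed by $\varphi$. Each $\alpha\sigma$ is a sum of at most $C$ simplices.

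Say that a vertex $p$ of $\mathcal T$ \emph{comes from} $\sigma$ if it is the image under $\varphi$ of a vertex of the subdivision of $\sigma$. Then the height of $p$ is comparable to $\ell_\sigma$, and its projection to $\R^k$ is within $C\ell_\sigma$ of $f(x_\sigma)$.

\step{2}{Transfer back}
For each vertex $p$ in the image of $\varphi$, choose a simplex from which it comes, and let $\beta(p)$ be one of its vertices. This defines a simplicial map $\beta$ from the image of $\varphi$ to $\Delta$. By \eqref{eq:bilip},
\begin{equation}\label{eq:beta}
d(x_{\beta(p)},x_\sigma)\leq CL\ell_\sigma\quad\text{whenever $p$ comes from $\sigma$.}
\end{equation}
By induction on the dimension define $\gamma\sigma:=v_\sigma*(\sigma-\beta\alpha\sigma-\gamma\partial\sigma)$, where $v_\sigma$ is the first vertex of $\sigma$ and $\gamma:=0$ in dimension $-1$. Then $\partial\gamma+\gamma\partial=\id-\beta\alpha$. By \eqref{eq:beta}, each $\gamma\sigma$ is a sum of at most $C$ simplices of $\Delta$, all of whose vertices $v$ satisfy $d(x_v,x_\sigma)\leq CL\ell_\sigma$.

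\step{3}{Averaging over the position of a cut}
The half-space is contractible, so $\alpha A=\partial\theta$ for a finite $(k+1)$-chain $\theta$ of $\mathcal T$ with coefficients in $\R/\Z$. Give all $(k+1)$-simplices of $\mathcal T$ the orientation of $\R^{k+1}$. For a $k$-simplex $\xi$ of $\mathcal T$, the coefficient $\alpha A(\xi)$ is then, up to sign, the difference of the values of $\theta$ on the two sides of $\xi$.

For $u\in(0,1)$ let $\theta_u$ be the real chain which reduces to $\theta$ and has coefficients in $[u-1,u)$. It is finite, and $\partial\theta_u$ vanishes wherever $\alpha A$ does. If $|\alpha A(\xi)|=t$, then $|\partial\theta_u(\xi)|$ equals $1-t$ for a set of $u$ of measure $t$, and equals $t$ otherwise. Therefore
\[
\int_0^1|\partial\theta_u(\xi)|\,du\leq2\,|\alpha A(\xi)|\,.
\]
By \eqref{eq:beta} there is $u$ with $\|\beta\partial\theta_u\|\leq CL^k\M(A)$. Let $\tilde A$ be a real chain which reduces to $A$ and has $\M(\tilde A)=\M(A)$. The real cycle $a:=\beta\partial\theta_u+\partial\gamma\tilde A$ reduces to $\beta\alpha A+\partial\gamma A=A$ and satisfies the required bound.
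\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Structure of discrete cycles}\label{sec:structure}

In this section we reduce to cycles with an upper density bound, and we show that such cycles have large pieces which satisfy an estimate like \eqref{eq:bilip}.

\begin{definition}
A discrete cycle $A$ is \emph{$\Lambda$-regular} if $\mu_A(Q(x,t))\leq\Lambda t^k$ for all $x\in Z$ and $t>0$.
\end{definition}

\begin{proposition}\label{prop:regular}
There is $\Lambda=\Lambda(k,\lambda)$ such that every discrete cycle $A$ is a finite sum of $\Lambda$-regular discrete cycles $A_i$ with $\sum_i\M(A_i)\leq C\M(A)$.
\end{proposition}

\begin{proof}
Let an integer $n\geq1$ and a number $\Lambda_0\geq1$ be given. They will be chosen in Step~2, and the constants $C$ in Steps~1--3 do not depend on them. Suppose that $A$ is not $\Lambda_0$-regular. We split off a regular cycle in such a way that the mass decreases.

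\step{1}{A small box of large density}
The sizes $t$ of the boxes which violate $\Lambda_0$-regularity are at least $\delta$. Choose such a box $Q(x,t)$ with $t$ less than twice their infimum. Then $\mu_A(Q(x,t))>\Lambda_0t^k$, while no box of size at most $t/2$ violates the bound. Any box of size $100t$ is covered by $C$ boxes of size $t/2$ and by $C$ simplices with $t/4<\ell_\sigma\leq100t$. All coefficients have norm at most $\frac12$, so
\begin{equation}\label{eq:small-scales}
\mu_A(Q(x',t'))\leq C\Lambda_0t'^k\quad\text{for all }x'\in Z\text{ and }t'\leq100t\,.
\end{equation}
Put $s:=t/(300n)$. Among the radii $r=2t+it/n$ with $1\leq i\leq n$, choose one for which
\begin{equation}\label{eq:annulus}
\mu_A\big(\{\sigma\in Q(x,4t)\colon r-t/n<d(x_\sigma,x)<r\}\big)\leq C\Lambda_0t^k/n\,.
\end{equation}
Let $H$ be the cone over $A$, and set
\[
\rho:=\max\{r-d(\cdot,x),0\}\,,\qquad U:=U^{\rm below}(\rho,s)\,,\qquad A':=\partial H_U\,.
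\]

\step{2}{Decrease of the mass}
If $\tau\in\bd U$ and $\ell_\tau\leq s/2$, then by \eqref{eq:layer} the box $Q_\tau$ lies in the set appearing in \eqref{eq:annulus}. The other $\tau\in\bd U$ satisfy $s/2<\ell_\tau\leq2s$ and $d(x_\tau,x)\leq4t$, so there are at most $C(n)$ of them. By \eqref{eq:layer-sum},
\begin{equation}\label{eq:lid}
\sum_{\tau\in\bd U}|H(\tau)|\,\ell_\tau^k\leq C\Lambda_0t^k/n+C(n)t^k\,.
\end{equation}
If $\sigma\in Q(x,t)$ and $\ell_\sigma\leq s/2$, then every coface $\tau$ of $\sigma$ has $\ell_\tau\leq s$ and $\rho(x_\tau)\geq t-16s>200s$. Thus all cofaces lie in $U$, and $(A-A')(\sigma)=0$. The remaining simplices of $Q(x,t)$ carry mass at most $C(n)t^k$. Applying \eqref{eq:cut} to the complement of $U$ and using \eqref{eq:lid}, we obtain
\[
\M(A-A')\leq\M(A)-\Lambda_0t^k+C\Lambda_0t^k/n+C(n)t^k\,.
\]
We choose first $n$ and then $\Lambda_0$, depending only on $k$ and $\lambda$, so that the right-hand side of \eqref{eq:lid} is at most $\Lambda_0t^k$ and
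\begin{equation}\label{eq:drop}
\M(A-A')\leq\M(A)-\tfrac12\Lambda_0t^k\,.
\end{equation}

\step{3}{Regularity of $A'$}
The cycle $A'$ is supported in $Q(x,4t)$. So \eqref{eq:cut}, \eqref{eq:small-scales} and \eqref{eq:lid} give $\M(A')\leq C\Lambda_0t^k$. This takes care of all boxes of size at least $t$.

Let $t'\leq t$. If $\tau$ has a face in $Q(x',t')$, then $Q_\tau\subset Q(x',51t')$ by \eqref{eq:adjacent}. Hence \eqref{eq:cut}, \eqref{eq:layer-sum} and \eqref{eq:small-scales} give
\[
\mu_{A'}(Q(x',t'))\leq C\mu_A(Q(x',51t'))\leq C\Lambda_0t'^k\,.
\]
Thus $A'$ is $\Lambda$-regular for some $\Lambda=\Lambda(k,\lambda)\geq\Lambda_0$.

\step{4}{Iteration}
We repeat the construction with $A-A'$ in place of $A$. By \eqref{eq:drop} each round lowers the mass by at least $\frac12\Lambda_0\delta^k$, so after finitely many rounds the remainder is $\Lambda_0$-regular. The mass of each cycle split off is at most $C$ times the corresponding decrease, and the bound on the total mass follows.
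\end{proof}

From now on $\Lambda$ is the constant of Proposition~\ref{prop:regular}. For the rest of the section $A$ is a $\Lambda$-regular discrete cycle, and $\mu:=\mu_A$.

Put $\eta:=1/(2n_0C_1)$ and call $\tau$ \emph{heavy} if $e(\tau)\geq\eta$. If $\tau$ is heavy and $\sigma\in Q_\tau$, then \eqref{eq:e} gives
\[
\mu(Q(x_\sigma,34\ell_\tau))\geq\mu(Q_\tau)\geq\eta_1(34\ell_\tau)^k
\]
for some $\eta_1=\eta_1(k,\lambda)>0$. We define the \emph{stopping scale} of a simplex $\sigma$ by
\[
r(\sigma):=\inf\{t\geq\ell_\sigma\colon\mu(Q(x_\sigma,t))\geq\eta_1t^k\}\,.
\]
If it is finite, the infimum is attained, since $t\mapsto\mu(Q(x_\sigma,t))$ is right-continuous. By construction,
\begin{equation}\label{eq:stop}
r(\sigma)\leq34\ell_\tau\quad\text{whenever $\tau$ is heavy and $\sigma\in Q_\tau$.}
\end{equation}

\begin{proposition}\label{prop:piece}
There is $L=L(k,\lambda)$ such that for every heavy $\tau$ one can find $F\subset Q_\tau$ with $\mu(F)\geq c\,\ell_\tau^k$ and
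\begin{equation}\label{eq:piece}
d(x_\sigma,x_{\sigma'})\leq L\big(|f_\tau(x_\sigma)-f_\tau(x_{\sigma'})|+r(\sigma)+r(\sigma')\big)\quad\text{for all }\sigma,\sigma'\in F\,.
\end{equation}
\end{proposition}

\begin{proof}
By scaling we may assume that $\ell_\tau=1$. We use the notation of Lemma~\ref{lem:coeff}, and write $f:=f_\tau$ and $Q^*:=Q(x_\tau,40)$. Regularity gives $\mu(Q^*)\leq C$. For $u\in\R^k$, a set $\mathcal S$ of $k$-simplices, $x\in Z$ and $t>0$ put
\[
m_u(\mathcal S):=\sum_{\substack{\sigma\in\mathcal S\\|f(x_\sigma)-u|\leq50\ell_\sigma}}|A(\sigma)|\,,\qquad
g(u;x,t):=\sum_{\sigma\in Q(x,t)}\omega^u(\sigma)A(\sigma)\in\R/\Z\,.
\]
These play the roles of the mass and of the net charge of the slice of $A$ over $u$. By Lemma~\ref{lem:coeff},
\begin{equation}\label{eq:dominate}
|\omega^u(\sigma)A(\sigma)|\leq m_u(\{\sigma\})\,,\qquad|\kappa^y_\tau(\sigma)A(\sigma)|\leq(k+1)\,m_{y_\tau}(\{\sigma\})\,.
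\end{equation}
Moreover,
\begin{equation}\label{eq:fubini}
\int_{\R^k}m_u(\mathcal S)\,du=100^k\mu(\mathcal S)\,.
\end{equation}
We shall choose constants $K$, $\e$, $s$ and $L$ in this order, all depending only on $k$ and $\lambda$.

\step{1}{Variation of the charges}
The finitely many hyperplanes $\{u_w=d(x_v,x_w)\}$, with $w\in I_\tau$ and $v\in V$, divide $\R^k$ into open cells on which $\chi^u$ is constant. Consider the measure
\[
\nu:=\sum_{\sigma\in Q^*}|A(\sigma)|\,\ell_\sigma\sum_{w\in I_\tau}\sum_{v\in\sigma}\mathcal H^{k-1}\mres\big\{u\colon u_w=d(x_v,x_w),\ |u-f(x_\sigma)|\leq8\ell_\sigma\big\}\,.
\]
Its total mass is at most $C\mu(Q^*)\leq C$.

Let $u$ and $u'$ lie in two cells with a common facet contained in $\{u_w=\vartheta\}$. Since $\omega$ is a cocycle, the prism identity gives $\omega^{u'}(\sigma)-\omega^u(\sigma)=b(\partial\sigma)$, where
\[
b[v_0,\dots,v_{k-1}]:=\sum_{p=0}^{k-1}(-1)^p\,\omega\big(\chi^u(v_0),\dots,\chi^u(v_p),\chi^{u'}(v_p),\dots,\chi^{u'}(v_{k-1})\big)\,.
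\]
We have $|b|\leq k$. By Lemma~\ref{lem:coeff}(ii), $b(\xi)\neq0$ forces $\xi$ to have a vertex $v$ with $d(x_v,x_w)=\vartheta$. It also forces every coordinate of $\chi^u$ other than $w$ to be nonconstant on $\xi$. In that case, for each $\sigma\supset\xi$, the whole facet lies within $8\ell_\sigma$ of $f(x_\sigma)$.

Let $x\in Z$ satisfy $d(x,x_\tau)\leq17$, and put $d_x(\xi):=d(x,x_\xi)+\ell_\xi$ for simplices of any dimension. Denote incidence numbers by $[\sigma:\xi]$. Since $\partial A=0$,
\[
g(u';x,t)-g(u;x,t)=\sum_\sigma\sum_{\xi\subset\sigma}[\sigma:\xi]\,b(\xi)\big(\one_{\{d_x(\sigma)\leq t\}}-\one_{\{d_x(\xi)\leq t\}}\big)A(\sigma)\,,
\]
where $\xi$ runs over the $(k-1)$-faces of $\sigma$. By \eqref{eq:adjacent}, $|d_x(\sigma)-d_x(\xi)|\leq17\ell_\sigma$. For $t\leq1$ the bracket vanishes unless $\sigma\in Q(x,18)\subset Q^*$. Hence $\int_0^1|g(u';x,t)-g(u;x,t)|\,dt$ is at most $C$ times the density of $\nu$ at any interior point of the facet.

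Now fix $u'$ in any cell. We have shown that the piecewise constant function $\phi(u):=\int_0^1|g(u;x,t)-g(u';x,t)|\,dt$ satisfies $|D\phi|\leq C\nu$. Let $M\nu(u):=\sup_{r>0}r^{-k}\nu(B(u,r))$. We apply the pointwise estimate
\[
|\phi(u)-\phi(u')|\leq C|u-u'|\big(M|D\phi|(u)+M|D\phi|(u')\big)\,,
\]
which holds at Lebesgue points of a function in $BV_{\rm loc}(\R^k)$; see \cite[proof of Theorem 5.34]{AFP}. Let $G$ be the set of all $u$ which lie in an open cell and satisfy $M\nu(u)\leq K$ and $m_u(Q^*)\leq K$. Then
\begin{equation}\label{eq:lipschitz}
\int_0^1|g(u;x,t)-g(u';x,t)|\,dt\leq CK|u-u'|\quad\text{for }u,u'\in G,\ d(x,x_\tau)\leq17\,.
\end{equation}
By the weak type estimate for $M\nu$ and by \eqref{eq:fubini}, the complement of $G$ has measure at most $C/K$. We fix $K$ so that $y_\tau\notin G$ has probability at most $\eta/4$.

\step{2}{Many simplices lie close to a charged slice}
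Let $\e>0$ and $0<s\leq\frac14$. We say that a box $Q(x,t)$ is \emph{neutral} for $u$ if
\[
|g(u;x,t)|\leq3\e\qquad\text{and}\qquad m_u\big(Q(x,3t)\sm Q(x,t)\big)\leq\e\,.
\]
For $\sigma\in Q_\tau$ with $3r(\sigma)\leq s$, a \emph{witness} is a point $u\in G$ with $|u-f(x_\sigma)|\leq150\,r(\sigma)$ for which none of the boxes $Q(x_\sigma,t)$ with $3r(\sigma)\leq t\leq s$ is neutral. Let $F_0$ be the set of those $\sigma\in Q_\tau$ which either satisfy $3r(\sigma)>s$ or have a witness. We claim that, for suitable $\e$ and $s$,
\begin{equation}\label{eq:F0}
\mu(F_0)\geq c\,.
\end{equation}

Apply Vitali's argument to the boxes $Q(x_\sigma,r(\sigma))$ with $\sigma\in Q_\tau\sm F_0$. We obtain disjoint boxes $Q(x_i,r_i)\subset Q^*$ among them such that the boxes $Q(x_i,3r_i)$ cover $Q_\tau\sm F_0$. By the definition of the stopping scale, $\sum_ir_i^k\leq\mu(Q^*)/\eta_1\leq C$. Let $n(u)$ be the number of indices $i$ with $|u-f(x_i)|\leq150r_i$. Then $\int_{\R^k}n(u)\,du\leq C$, with $C$ independent of $\e$ and $s$. Only these $n(u)$ indices can have $m_u(Q(x_i,3r_i))>0$.

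Fix $u\in G$. For each of these indices, $u$ is not a witness for the corresponding simplex. So there is $t_i\in[3r_i,s]$ such that $Q(x_i,t_i)$ is neutral for $u$. A second application of Vitali's argument gives at most $n(u)$ disjoint neutral boxes $Q(x_i,t_i)$, $i\in\mathcal I$, such that the boxes $Q(x_i,3t_i)$ contain every $\sigma\in Q_\tau\sm F_0$ with $m_u(\{\sigma\})>0$. When $y_\tau=u$, it follows from \eqref{eq:dominate} and Lemma~\ref{lem:coeff}(i) that
\begin{equation}\label{eq:split}
|H^y(\tau)|\leq\sum_{i\in\mathcal I}\Big|\sum_{\sigma\in Q(x_i,t_i)}\kappa^y_\tau(\sigma)A(\sigma)\Big|+(k+1)\big(\e\,n(u)+m_u(F_0)\big)\,.
\end{equation}

The boxes in \eqref{eq:split} do not depend on the radii $y_w$ with $w\notin I_\tau$, and we now average over those radii. All vertices $v$ of simplices in $Q(x_i,t_i)$ satisfy $d(x_v,x_i)\leq8s$. At most $C$ vertices $w$ with $\ell_w\in\{\frac12,1\}$ can cut this set, and each $w\notin I_\tau$ does so with probability at most $Cs$. If none of them does, then Lemma~\ref{lem:coeff}(iii) and neutrality bound the $i$-th term of \eqref{eq:split} by $3\e$. In any case that term is at most $(k+1)m_u(Q(x_i,t_i))$. Since the boxes are disjoint subsets of $Q^*$, we get
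\[
\EE\big[\,|H^y(\tau)|\ \big|\ y_\tau=u\,\big]\leq C\e\,n(u)+CsK+Cm_u(F_0)\quad\text{for }u\in G\,.
\]
We integrate in $u$, using \eqref{eq:fubini} and the bound $2^k$ on the density of $y_\tau$. As $\tau$ is heavy,
\[
\eta\leq e(\tau)\leq\frac\eta4+C\e+CsK+C\mu(F_0)\,.
\]
We fix $\e$ and $s$ so that the second and third terms are at most $\eta/4$ each. This proves \eqref{eq:F0}.

\step{3}{Scales at which \eqref{eq:piece} can fail}
Let $F_1:=\{\sigma\in F_0\colon3r(\sigma)\leq s\}$, and fix a witness $u_\sigma$ for each $\sigma\in F_1$. Call an integer $n$ with $2^n\leq s$ \emph{bad} for $\sigma$ if
\[
m_{u_\sigma}\big(Q(x_\sigma,2^{n+2})\sm Q(x_\sigma,2^{n-1})\big)>\e\,.
\]
These sets lie in $Q^*$, and no simplex belongs to more than three of them. So at most $N_1:=\lceil3K/\e\rceil$ integers are bad for $\sigma$.

Suppose that $\sigma,\sigma'\in F_1$ violate \eqref{eq:piece}. Let $D:=d(x_\sigma,x_{\sigma'})\in[2^n,2^{n+1})$, and assume that $2^n\leq s$. We show that, if $L$ is large enough, then $n$ is bad for $\sigma$, and by symmetry also for $\sigma'$.

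Choose an integer $n'\in[n-N_1-2,n-2]$ which is not bad for $\sigma'$, and put $t':=2^{n'}$. Then $t'\geq2^{-N_1-3}D$, while $r(\sigma')<D/L$. So $3r(\sigma')\leq t'\leq s$ for large $L$, and $Q(x_{\sigma'},t')$ is not neutral for $u_{\sigma'}$. The second condition for neutrality does hold, because $n'$ is not bad. Hence $|g(u_{\sigma'};x_{\sigma'},t')|>3\e$, and by \eqref{eq:dominate},
\[
|g(u_{\sigma'};x_{\sigma'},t)|>2\e\quad\text{for all }t\in[t',2t']\,.
\]
On the other hand, the failure of \eqref{eq:piece} implies $|u_\sigma-u_{\sigma'}|\leq150D/L$. For large $L$, \eqref{eq:lipschitz} therefore gives
\[
\int_{t'}^{2t'}|g(u_\sigma;x_{\sigma'},t)-g(u_{\sigma'};x_{\sigma'},t)|\,dt\leq\e t'\,.
\]
Thus $|g(u_\sigma;x_{\sigma'},t)|>\e$ for some $t\leq2t'\leq2^{n-1}$, and \eqref{eq:dominate} yields $m_{u_\sigma}(Q(x_{\sigma'},2^{n-1}))>\e$. This box is contained in $Q(x_\sigma,2^{n+2})\sm Q(x_\sigma,2^{n-1})$. Hence $n$ is bad for $\sigma$.

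\step{4}{Selection of $F$}
Enlarge $L$ so that $L\geq102/s$. All $\sigma,\sigma'\in Q_\tau$ satisfy $d(x_\sigma,x_{\sigma'})\leq34$, so \eqref{eq:piece} holds whenever one of them belongs to $F_0\sm F_1$. Declare in addition that all integers $n$ with $s<2^n\leq34$ are bad for every $\sigma\in F_1$. Each $\sigma\in F_1$ still has at most $C$ bad integers.

For each $n$ we colour $Z$ with at most $C$ colours, so that points at distance in $[2^n,2^{n+1})$ get different colours. To do this, take a maximal $2^{n-2}$-separated set and colour it so that distinct points within distance $2^{n+2}$ get different colours. Then give each point of $Z$ the colour of a nearest point of this set.

For each $n$ select one colour uniformly at random, independently for different $n$. Let $F$ consist of $F_0\sm F_1$ and of those $\sigma\in F_1$ for which $x_\sigma$ has the selected colour at every $n$ that is bad for $\sigma$. By Step~3, no two elements of $F$ violate \eqref{eq:piece}. Each element of $F_0$ belongs to $F$ with probability at least $c$. By \eqref{eq:F0}, some selection has $\mu(F)\geq c$.
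\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Lifting of arbitrary discrete cycles}

\subsection{The lifting theorem}
The following is the discrete form of Theorem~\ref{thm:main}. Its constant does not depend on $\delta$ or $J$, that is, on the number of scales in $Y$.

\begin{theorem}\label{thm:lift}
Every discrete cycle $A$ has a lifting $a$ with $\|a\|\leq C\M(A)$, where $C$ depends only on $k$ and $\lambda$.
\end{theorem}

\subsection{Proof of the lifting theorem}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Liftings can be added, so by Proposition~\ref{prop:regular} we may assume that $A$ is $\Lambda$-regular. Let $H$ be the cone over $A$.

\step{1}{Covering the heavy simplices}
We construct regions $U_1,U_2,\dots$ inductively. If some heavy simplex lies outside $U_1\cup\dots\cup U_{i-1}$, let $\tau_i$ be one for which $s_i:=\ell_{\tau_i}$ is largest. Let $F_i\subset Q_{\tau_i}$ be given by Proposition~\ref{prop:piece}, and put
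\[
\rho_i(z):=\min_{\sigma\in F_i}\big(d(z,x_\sigma)+r(\sigma)\big)\,,\qquad U_i:=U^{\rm above}(\rho_i,s_i)\,.
\]
Suppose that $\tau$ is heavy, that $\ell_\tau\leq s_i$, and that $Q_\tau$ meets $F_i$. Then \eqref{eq:stop} gives $\rho_i(x_\tau)\leq51\ell_\tau$, so $\tau\in U_i$. In particular $\tau_i\in U_i$, and the construction stops after finitely many steps. For $j>i$ we have $s_j\leq s_i$ and $\tau_j\notin U_i$, so $Q_{\tau_j}$ misses $F_i$. The sets $F_i$ are therefore pairwise disjoint, and
\begin{equation}\label{eq:packing}
\sum_is_i^k\leq C\sum_i\mu_A(F_i)\leq C\M(A)\,.
\end{equation}

\step{2}{Decomposition of the cycle}
For $i\geq1$ let $U_i':=U_i\sm(U_1\cup\dots\cup U_{i-1})$, and let $U_0'$ be the set of $(k+1)$-simplices which lie in no $U_i$. The discrete cycles $A_i:=\partial H_{U_i'}$, $i\geq0$, add up to $A$.

If $\sigma$ is mixed for none of the regions $U_i$, then all its cofaces lie in the same $U_i'$, and $\sum_i|A_i(\sigma)|=|A(\sigma)|$. If $\sigma$ is mixed for some $U_i$, then all its cofaces lie in $\bd U_i$, and $\sum_j|A_j(\sigma)|\leq\sum_{\tau\supset\sigma}|H(\tau)|$.

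For $\tau\in\bd U_i$ we have $Q_\tau\subset Q(x_{\tau_i},300s_i)$. Hence \eqref{eq:layer-sum}, regularity and \eqref{eq:packing} give
\begin{equation}\label{eq:total}
\begin{split}
\sum_{i\geq0}\M(A_i)&\leq\M(A)+(k+2)\sum_{i\geq1}\sum_{\tau\in\bd U_i}|H(\tau)|\,\ell_\tau^k\\
&\leq\M(A)+C\sum_{i\geq1}s_i^k\leq C\M(A)\,.
\end{split}
\end{equation}

\step{3}{Lifting the pieces}
No simplex of $U_0'$ is heavy, so $|H(\tau)|<1/(2n_0)$ on $U_0'$ by Lemma~\ref{lem:choice}. Thus Lemma~\ref{lem:small} applies to $A_0$.

Let $i\geq1$, and let $W_i$ be the set of vertices of simplices in $U_i$. For each $v\in W_i$ there is $\sigma\in F_i$ with $d(x_v,x_\sigma)+r(\sigma)\leq416\ell_v$. Since $f_{\tau_i}$ is $1$-Lipschitz, \eqref{eq:piece} implies
\[
d(x_v,x_w)\leq416(L+1)\big(|f_{\tau_i}(x_v)-f_{\tau_i}(x_w)|+\ell_v+\ell_w\big)\quad\text{for all }v,w\in W_i\,.
\]
Thus Proposition~\ref{prop:codim} applies to $A_i$.

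In both cases $A_i$ has a lifting $a_i$ with $\|a_i\|\leq C\M(A_i)$. By \eqref{eq:total}, $a:=\sum_ia_i$ is the required lifting of $A$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{thm:main}}\label{sec:final}

We combine Proposition~\ref{prop:discretise} with Theorem~\ref{thm:lift}. In this section the constants may also depend on $c_X$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first inequality holds because integral currents are normal. For the second we may assume that $T\neq0$ and that $T=\partial R$ for some $R\in\N_k(X)$. We must show that $\Fill^{\Z}_X(T)\leq C\M(R)$. Embed $X$ isometrically into $E:=\ell^\infty(X)$, which preserves masses. Let $\delta>0$, and let $Y\subset\Delta$ be the complexes associated with $Z:=\spt T$ and $\delta$.

\step{1}{An integral simplicial filling}
Let $a$ be the chain of Proposition~\ref{prop:discretise}. Since $\partial a$ has integer coefficients, the reduction $A$ of $a$ modulo $\Z$ is a discrete cycle, and $\M(A)\leq\M(a)\leq C\M(R)$. Let $a'$ be the lifting of $A$ given by Theorem~\ref{thm:lift}. Then $b:=a-a'$ is a chain of $\Delta$ with integer coefficients, and
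\[
\partial b=\partial a\,,\qquad\|b\|\leq C\M(R)\,.
\]

\step{2}{Realisation in $X$}
We define a chain map $\Psi$ from the integral chains of $\Delta$ of dimension at most $k$ to the integral currents of $X$, such that
\begin{equation}\label{eq:Psi}
\M(\Psi\xi)\leq C|\xi|^m\quad\text{for every $m$-simplex $\xi$ with $1\leq m\leq k$.}
\end{equation}
A vertex $v$ is sent to the unit mass at $x_v$, and an edge to a curve provided by quasiconvexity. For $m\geq2$ we let $\Psi\xi$ be a filling of the cycle $\Psi\partial\xi$ given by Theorem~\ref{thm:wenger}(i). Then \eqref{eq:Psi} follows by induction on $m$.

Put $T_\delta:=\Psi\partial a=\partial\Psi b$. By \eqref{eq:Psi}, Step~1 and Proposition~\ref{prop:discretise},
\begin{equation}\label{eq:Tdelta}
\Fill^{\Z}_X(T_\delta)\leq C\M(R)\,,\qquad\M(T_\delta)\leq C\M(T)\,.
\end{equation}

\step{3}{Passage to the limit}
On the simplices $\xi$ of $Y$ of level $0$ and dimension $m\leq k-1$ we construct a chain homotopy $\Theta$ between $\Psi$ and $\psi$, with values in the integral currents of $E$ and with $\M(\Theta\xi)\leq C\delta^{m+1}$. Put $\Theta:=0$ on vertices. For $m\geq1$ the cycle $\Psi\xi-\psi\xi-\Theta\partial\xi$ has mass at most $C\delta^m$, and we let $\Theta\xi$ be a filling given by Theorem~\ref{thm:wenger}(i) applied in $E$.

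Then $T_\delta-\psi\partial a=\partial\Theta\partial a$. By Proposition~\ref{prop:discretise} we have $\M(\Theta\partial a)\leq C\delta\M(T)$, and hence
\[
\Fill^{\Z}_E(T-T_\delta)\leq C\delta\,\M(T)\,.
\]
So $T_\delta\to T$ weakly in $E$ as $\delta\to0$. Lipschitz functions on $X$ extend to $E$, and bounded ones have bounded extensions, so the convergence also holds weakly in $X$. By \eqref{eq:Tdelta} and Theorem~\ref{thm:wenger}(ii), $\Fill^{\Z}_X(T-T_\delta)\to0$. We conclude that
\[
\Fill^{\Z}_X(T)\leq\liminf_{\delta\to0}\big(\Fill^{\Z}_X(T_\delta)+\Fill^{\Z}_X(T-T_\delta)\big)\leq C\M(R)\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:banach} and~\ref{cor:gromov}]
For Banach spaces and complete $\mathrm{CAT}(0)$ spaces, $c_X$ depends only on $k$. If $S$ is an integral filling of $nT$, then $S/n$ is a real filling of $T$, and Corollary~\ref{cor:banach} follows. Under the assumptions of Corollary~\ref{cor:gromov}, the Bishop--Gromov inequality shows that $M$ is $\lambda$-doubling with $\lambda=\lambda(m,\kappa)$. It remains to apply Theorem~\ref{thm:main} with $X=\ell^\infty(M)$ and $k=m+1$.
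\end{proof}

\end{document}
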